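# Base points of generalized theta linear series

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be any smooth complex projective curve of genus $g\ge2$, and let $\mathcal L$ be the determinant line bundle on $SU_X(r)$. We prove that $|\mathcal L|$ is base point free if and only if $r\le3$, or $r=4$ and $X$ is not hyperelliptic. The case $r=3$ is a conjecture of Beauville. We also prove that $|\mathcal L^k|$ is base point free for all $k>r/2$. This replaces the quadratic bound of Popa and Roth and is stronger than the linear bound proposed by Popa. Finally, on every curve, $|\mathcal L^k|$ has base points when $r\ge4k(k+1)$.

## 1. Introduction

Let $U_X(r,d)$ be the moduli space of semistable bundles of rank $r$ and degree $d$ on $X$. Let $SU_X(r,d)$ be a fibre of the determinant map, and write $SU_X(r)$ when the determinant is trivial. The Picard group of $SU_X(r,d)$ has an ample generator $\mathcal L$ [DN]. Beauville's survey [B1] and Popa's note [P1] concern two questions: when does $|\mathcal L|$ have base points, and which powers of $\mathcal L$ have none?

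**The system $|\mathcal L|$.** Let $r(X)$ be the least rank for which $|\mathcal L|$ has a base point on $SU_X(r)$. There are then base points in all higher ranks. The following was known.

- Raynaud [R] proved that $r(X)\ge3$ always, and that $r(X)\ge4$ if $g=2$ or $X$ is general.
- Beauville [B2] proved $r(X)\ge4$ for $g=3$. He conjectured this for every curve and asked whether $r(X)$ depends only on $g$ [B3, §6].
- After examples by Raynaud, Popa [P1] and others, Pauly [Pa] proved that $r(X)\le g+2$, and that $r(X)\le4$ if $X$ is hyperelliptic.

**Theorem A.** *For every curve $X$ of genus $g\ge2$,*
$$r(X)=\begin{cases}4&\text{if $X$ is hyperelliptic,}\\5&\text{otherwise.}\end{cases}$$

The inequality $r(X)\le4$ for hyperelliptic curves is Pauly's. The rest is proved in Sections 3 and 4.

The preprint [Hi] announced rank three base points on bielliptic curves of genus at least $5$. That claim is incompatible with Theorem A. I know of no published version of it, and I have not traced the discrepancy in its construction. Our proof makes no generality assumption on $X$, and Remark 3.6 gives a second way to finish the rank three case.

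**Powers of $\mathcal L$.** The best previous general bound is due to Popa and Roth [PR], improving [P2]: $|\mathcal L^k|$ is free on $SU_X(r)$ for $k\ge\lfloor r^2/4\rfloor$. Popa proposed the linear bounds $k\ge r-1$ on $SU_X(r)$ and $k\ge r+1$ on $U_X(r,0)$; see [P2, §5] and [P3, §7.5]. We prove more.

**Theorem B.** *Let $E$ be semistable of rank $r$. Let $n\ge1$, and let $\eta$ be a line bundle of degree $e$ with $\mu(E)+e/n=g-1$. Put $k=\gcd(n,e)$. If $k\ge2$ and $k>r/2$, then $H^0(E\otimes F)=0$ for a general stable bundle $F$ of rank $n$ and determinant $\eta$.*

*Consequently, for $r\ge2$, every $d$ and every $k>r/2$, the system $|\mathcal L^k|$ on $SU_X(r,d)$ is base point free. So is $|k\Theta|$, for every generalized theta divisor $\Theta$ on $U_X(r,d)$.*

The base points of multiples constructed in [P1], [He] and [CGT] have ranks that grow with the genus. This dependence can be removed.

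**Theorem C.** *On every curve of genus $g\ge2$, the system $|\mathcal L^k|$ on $SU_X(r)$ has base points whenever $r\ge4k(k+1)$.*

The threshold for freeness therefore lies between roughly $\sqrt r/2$ and $r/2$. We do not determine its exact order of growth.

## 2. Conventions and standard facts

We write $K$ for the canonical bundle, $J=\operatorname{Pic}^0(X)$, $\theta$ for the principal polarization, and $\equiv$ for numerical equivalence. We often omit the tensor sign before a line bundle. Projective spaces parametrize lines.

A bundle $E$ with $\chi(E)=0$ is semistable exactly when all its subsheaves have $\chi\le0$. We say that $E$ *has no theta divisor* if $H^0(EL)\ne0$ for all $L\in J$. By [BNR], the base points of $|\mathcal L|$ on $SU_X(r)$ are exactly the twists with trivial determinant of such semistable bundles.

**(2.1) Principal parts.** Fix a local parameter $t$ at $p\in X$. For a bundle $W$, let $\partial_p:W_p\to H^1(W)$ send $w$ to the class of the principal part $w/t$. This map is Serre dual to evaluation at $p$. Hence the images of the $\partial_p$, for $p$ in any dense open set, span $H^1(W)$.

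**(2.2) The Petri pairing.** For any bundle $V$ and general $L\in J$, the pairing
$$H^0(VL)\otimes H^0(V^*L^{-1}K)\to H^0(K)$$
is zero. Indeed, where $h^0(VL)$ is locally constant, all sections deform with $L$. They are therefore killed by cup product with $H^1(\mathcal O_X)$.

**(2.3) Constancy.** A rational map $\sigma$ on $\operatorname{Pic}^d(X)$ satisfying $\sigma(L)=\sigma(L(x-y))$ for general $(L,x,y)$ is constant. This follows by iterating the equality $g$ times.

**(2.4) Line bundles on $J$.** For $A\in\operatorname{Pic}^1(X)$ and $B\in\operatorname{Pic}^{-1}(X)$, embed $X$ in $J$ by
$$i_A(y)=A(-y),\qquad j_B(y)=B(y).$$
A line bundle $N$ on $J$ determines $\nu_N\in\operatorname{End}(J)$ by
$$i_{A\alpha}^*N\cong i_A^*N\otimes\nu_N(\alpha),\qquad j_{B\alpha}^*N\cong j_B^*N\otimes\nu_N(\alpha)^{-1}.$$
This is the usual injection $NS(J)\to\operatorname{End}(J)$, with $\nu_\theta=1$. We use two standard consequences of the theory in [BL].

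(a) If $N$ is ample, then $\nu_N$ acts on $T_0J$ as a positive Hermitian operator with trace $N\cdot X$ and determinant $h^0(N)\ge1$. The inequality of arithmetic and geometric means gives $N\cdot X\ge g$, with equality only if $N\equiv\theta$.

(b) Suppose a positive multiple of the class of $N$ is effective, but $N$ is not ample. Then $J_0=(\ker\nu_N)^0$ is nonzero. Every effective divisor whose class is a multiple of that of $N$ is a union of cosets of $J_0$. A rational function whose zeros and poles lie on such divisors is therefore $J_0$-invariant.

Let $\mathcal P_d$ be the Poincaré bundle on $\operatorname{Pic}^d(X)\times X$, normalized to be trivial over a fixed point $x_0\in X$. Let $\pi$ be the first projection. For $E$ of rank $r$, Grothendieck–Riemann–Roch gives
$$c_1\big(R\pi_*(E\otimes\mathcal P_d)\big)\equiv-r\theta.\tag{1}$$

## 3. Ranks at most four

In this section, $E$ is a semistable bundle of rank $r\le4$ with $\chi(E)=0$ and no theta divisor. By Serre duality, $E'=E^*K$ has the same properties. We prove that $r=4$ and that $X$ is hyperelliptic.

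### The general section

**Lemma 3.1.** *(i) If $V\subset E$ is a subbundle with $H^0(VL)\neq0$ for general $L\in J$, then $\operatorname{rk}V\ge3$.*

*(ii) For general $L\in J$, we have $h^0(EL)=h^1(EL)=1$.*

*Proof.* For general $L\in\operatorname{Pic}^d(X)$, put $h^i(d)=h^i(VL)$. Let $S_L\subset V$ be the smallest subbundle with $H^0(S_LL)=H^0(VL)$, and let $s(d)$ be its rank. Evaluation at a general point gives
$$s(d)=h^0(d)-h^0(d-1).$$
We have $S_{L(-x)}\subset S_L\subset S_{L(x)}$. We claim that
$$s(-1)<s(0)<s(1).\tag{2}$$

If either inequality were an equality, then $S_L=S_{L(x-y)}$ for general $L\in J$ and general $x,y$. By (2.3), $S_L$ would be a fixed subbundle $S$. The bundle $SL$ is generically generated by its sections, so (2.2) gives $H^1(SL)=0$. Then $\chi(S)>0$, contradicting semistability. This proves (2).

Since $\chi(V)\le0$, we have $h^1(0)>0$. Hence $s'=h^1(0)-h^1(1)$ is positive. Riemann–Roch gives $s(1)=\operatorname{rk}V-s'$, and so
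$$s(0)+s'<\operatorname{rk}V.$$
This proves (i).

Now take $V=E$. Then $s'$ is the number $s(0)$ attached to $E'$. Since $r\le4$, we may assume $s(0)=1$, after exchanging $E$ and $E'$ if necessary. By (2), $s(-1)=0$. Thus $h^0(-1)=0$ and $h^0(0)=1$. ∎

For general $L\in J$ we therefore have nonzero maps, unique up to scalars,
$$\phi_L:L^{-1}\to E,\qquad\psi_L:E\to KL^{-1}.$$
By (2.2), $\psi_L\phi_L=0$.

**Lemma 3.2.** *For general $L\in J$, the maps $\phi_L$ and $\psi_L$ vanish nowhere. The locus of $A\in\operatorname{Pic}^1(X)$ with $H^1(EA)\ne0$ has codimension at least two.*

*Proof.* Let $S_L$ be the saturation of the image of $\phi_L$. Its isomorphism class defines a rational map from $J$ to a component of $\operatorname{Pic}(X)$. Such a map is a homomorphism followed by a translation.

Suppose that for general $L$ the map $\phi_L$ has a zero $x$. Then $S_L\otimes L(y-x)$ has a section for every $y$. Hence $S_{L(y-x)}=S_L$ for $y$ near $x$. The homomorphism therefore kills the curve $X-x$, so it is zero. Thus $S_L$ is isomorphic to a fixed line bundle $S$, with $H^0(SL)\ne0$ for general $L$. This forces $\deg S\ge g$, contradicting semistability. The same argument for $E'$ treats $\psi_L$.

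A nonzero effective divisor in $\operatorname{Pic}^1(X)$ meets every curve $\{L(y):y\in X\}$, because that curve has class $\theta^{g-1}/(g-1)!$. If the locus in the statement contained a divisor, the general $\psi_L$ would therefore have a zero. ∎

The sheaf $\pi_*(E\otimes\mathcal P_0)$ is reflexive of rank one, hence a line bundle. Call it $N^{-1}$. On $J\times X$, evaluation gives
$$\Phi:\pi^*N^{-1}\otimes\mathcal P_0^{-1}\to E,$$
which restricts to $\phi_L$ for general $L$.

The zero locus $Z$ of $\Phi$ has codimension at least two. Indeed, $Z$ does not dominate $J$, by Lemma 3.2. It contains no divisor $\Delta\times X$, since otherwise a local generator of $\pi_*(E\otimes\mathcal P_0)$ could be divided by an equation of $\Delta$.

For general $q\in X$, we obtain a rational map
$$f_q:J\dashrightarrow\mathbb P(E_q),\qquad L\mapsto\operatorname{im}\phi_L(q).$$
It is defined by a linear system without fixed component in the line bundle $N_q=N\otimes\mathcal P_0|_{J\times q}$, and $N_q\equiv N$. A general curve $i_A(X)$ misses the base locus. Thus
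$$(f_q\circ i_A)^*\mathcal O(1)\cong i_A^*N_q\quad\text{for general }A.\tag{3}$$

Let $N'$ be the line bundle attached in the same way to $E'$.

**Lemma 3.3.** *The line bundles $N,N'$ are ample, and $N\cdot X+N'\cdot X\le rg$.*

*Proof.* If $N$ were not ample, (2.4b) would make $f_q$ invariant under a nonzero abelian subvariety $J_0$, independent of the general point $q$. The subbundle $\operatorname{im}\phi_L$ would then be constant along general cosets of $J_0$. This is impossible, since it is isomorphic to $L^{-1}$. The same applies to $N'$.

By relative duality, the dual of $R^1\pi_*(E\otimes\mathcal P_0)$ is $[-1]^*(N')^{-1}$. By (1), $r\theta-N-N'$ is then the class of the divisorial part of the torsion of this $R^1$. It is therefore effective. ∎

### Excluding rank three

For general $A\in\operatorname{Pic}^1(X)$, the space $H_A=H^0(EA)$ has dimension $r$, by Lemma 3.2. Consider the curve
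$$c_A:X\dashrightarrow\mathbb P(H_A),\qquad y\mapsto H^0(EA(-y)).$$
Evaluation at $q$ has kernel $c_A(q)$ and sends $c_A(y)$ to $f_q(A(-y))$. Hence
$$f_q\circ i_A\ \text{ is the projection of }c_A\text{ from the point }c_A(q).\tag{4}$$

**Lemma 3.4.** *For general $A$, the linear span of $c_A(X)$ has dimension at least three. In particular, $r=4$ and $c_A(X)$ spans $\mathbb P(H_A)$.*

*Proof.* By Lemma 3.1(i), the images of the $\phi_L$ do not lie in a subbundle of rank two. So for general $q$, the image of $f_q$ is not contained in a line.

Suppose the lemma fails, and fix a general $q$. The map $f_q\circ i_A$ is nonconstant by (3) and ampleness. By (4), its image is a line $\ell(A)\subset\mathbb P(E_q)$. The rational map $\ell$ is nonconstant by the previous paragraph.

Fix a general $G\in\operatorname{Pic}^2(X)$. By (2.3), the family of lines
$$\gamma(x)=\ell(G(-x))$$
is nonconstant. Two general members $\gamma(x),\gamma(y)$ meet at $f_q(G(-x-y))$, and this point moves with $y$. Lines that meet pairwise and are not concurrent lie in one plane $\Pi$. So $\gamma$ is a map $X\to\Pi^*$ whose image is a curve other than a line. Let $\rho:X\to Y$ be the induced map to the normalization of that curve.

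The line of $\Pi^*$ joining $\gamma(x)$ and $\gamma(y)$ corresponds to the point $f_q(G(-x-y))$. Thus $f_q\circ i_{G(-x)}$ is the projection of $\gamma$ from $\gamma(x)$. For general $x$, this is a smooth point of the image. Now (3) gives
$$i_{G(-x)}^*N_q\cong\gamma^*\mathcal O(1)\otimes\rho^*\mathcal O_Y(-\rho(x)).$$
Comparing two values of $x$ and using (2.4), we get
$$\nu_N=\rho^*\circ\operatorname{Nm}_\rho.$$

Since $N$ is ample, $\nu_N$ is an isogeny, so $Y$ has genus $g$. As $g\ge2$, the map $\rho$ is an isomorphism. Hence $\nu_N=1$ and $N_q\equiv\theta$. But then $h^0(N_q)=1$, although $f_q$ is nonconstant. This is a contradiction. ∎

This proves Beauville's conjecture. It also shows that $E$ is stable, since otherwise one of its Jordan–Hölder factors would have smaller rank and no theta divisor.

### Rank four

**Lemma 3.5.** *The classes $N-\theta$ and $N'-\theta$ are ample, and $N\equiv2\theta$.*

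*Proof.* Put $\mathcal H=\pi_*(E\otimes\mathcal P_1)$. By (1) and Lemma 3.2, $c_1(\mathcal H)\equiv-r\theta$. For each $y\in X$, the subsheaf
$$\mathcal H_y=\pi_*(E(-y)\otimes\mathcal P_1)\subset\mathcal H$$
is a translate of $N^{-1}$. For general $y_1,\dots,y_r$, the map $\bigoplus\mathcal H_{y_i}\to\mathcal H$ is generically an isomorphism, because $c_A(X)$ spans $\mathbb P(H_A)$. Its determinant $[y_1\cdots y_r]$ is a nonzero section of a line bundle of class $r(N-\theta)$.

Suppose $N-\theta$ is not ample. By (2.4b), $J_0=\ker(\nu_N-1)^0$ is nonzero. Choose one more general point $y_0$. In the projective frame $c_A(y_1),\dots,c_A(y_r),c_A(y_0)$, the point $c_A(y)$ has homogeneous coordinates
$$z_i=\frac{[y_1\cdots y_{i-1}\,y\,y_{i+1}\cdots y_r]}{[y_1\cdots y_{i-1}\,y_0\,y_{i+1}\cdots y_r]}.$$
For general $y$, the ratios $z_i/z_j$ are rational functions of $A$, and they are $J_0$-invariant by (2.4b).

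So for general $A$ and general $\alpha\in J_0$, the maps $c_A$ and $c_{A\alpha}$ differ by a projective isomorphism. By (3) and (4), $i_A^*N_q\cong i_{A\alpha}^*N_q$. Thus $\nu_N$ is zero on $J_0$, where it is also the identity. This contradiction shows that $N-\theta$ is ample. The same proof applies to $N'$.

By (2.4a), both $N\cdot X$ and $N'\cdot X$ are at least $2g$. By Lemma 3.3 their sum is at most $4g$. The equality case of (2.4a) gives $N-\theta\equiv\theta$. ∎

**Remark 3.6.** Rank three can also be excluded without Lemma 3.4. If $r=3$, then $c_A(X)$ spans $\mathbb P(H_A)=\mathbb P^2$ simply because its projection (4) is nonconstant. The ampleness argument just given then applies, and Lemma 3.3 yields $4g\le3g$.

**Proposition 3.7.** *The curve $X$ is hyperelliptic.*

*Proof.* We may assume $g\ge3$. The map $(B,y)\mapsto(B(y),y)$ is an isomorphism $\operatorname{Pic}^{-1}(X)\times X\to J\times X$. So for general $B$, the curve $\{(B(y),y):y\in X\}$ misses $Z$. Restricting $\Phi$ to this curve gives a line subbundle $\Lambda_B\subset E$, whose fibre at a general $y$ is $\operatorname{im}\phi_{B(y)}(y)$.

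The pullback $(j_B\times1)^*\mathcal P_0$ is $\big(\mathcal O(-x_0)\boxtimes B\big)(\Delta_X)$, where $\Delta_X$ is the diagonal. Hence
$$\Lambda_B\cong j_B^*N^{-1}\otimes KB^{-1}(x_0).$$
Since $N\equiv2\theta$, this bundle has degree zero. By (2.4), it is isomorphic to $BC^{-1}$ for a fixed $C\in\operatorname{Pic}^{-1}(X)$. Lemma 3.1(ii) now gives
$$\Lambda_B=\operatorname{im}\phi_{CB^{-1}}.\tag{5}$$

Every map $\sigma:E\to KB^{-1}$ kills $\Lambda_B$. Indeed, $\sigma\phi_{B(y)}$ is a section of $K(y)$, and every section of $K(y)$ vanishes at $y$. Apply this to the composite of $\psi_{B(y)}$ with the inclusion $KB^{-1}(-y)\subset KB^{-1}$. By (5),
$$\psi_{B(y)}\,\phi_{CB^{-1}}=0\quad\text{for general }(B,y).$$
The involution $(B,y)\mapsto(CB^{-1}(-y),y)$ exchanges $B(y)$ and $CB^{-1}$. Therefore
$$\psi_{CB^{-1}}\,\phi_{B(y)}=0\quad\text{for general }(B,y).\tag{6}$$

Fix a general $B$ and put $L=CB^{-1}$. Since $\psi_L\phi_L=0$, we have an exact sequence
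$$0\to\Lambda_B\otimes B\to(\ker\psi_L)\otimes B\to W\to0.$$
By Lemma 3.2, $W$ is a bundle of rank two and degree $2g-4$.

By (6), for general $y$ the map $\phi_{B(y)}$ is a meromorphic section of $(\ker\psi_L)\otimes B$. Its only pole is a simple pole at $y$, with nonzero principal part in $\Lambda_B\otimes B$. Its image in $W$ is therefore regular, and the coboundary of that image is the class of the principal part. By (2.1), the map $H^0(W)\to H^1(\Lambda_B\otimes B)$ is surjective. Since $\deg(\Lambda_B\otimes B)=-1$, we obtain
$$h^0(W)\ge g.$$

Choose a line subbundle $W_1\subset W$ of degree $a\ge0$. It comes from a rank two subbundle of $E$ of degree $a+1$. Stability of $E$ gives $a\le2g-4$. So both $W_1$ and $W/W_1$ have degree between $0$ and $2g-4$. Clifford's inequality gives
$$g\le h^0(W_1)+h^0(W/W_1)\le\Big(\frac a2+1\Big)+\Big(\frac{2g-4-a}2+1\Big)=g.$$
Both line bundles attain Clifford's bound, and at least one has degree strictly between $0$ and $2g-2$. Hence $X$ is hyperelliptic [ACGH, III.1]. ∎

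## 4. A base point of rank five

Let $X$ be non-hyperelliptic. Choose general points $p_1,\dots,p_5$, with indices modulo $5$, and a line bundle $M$ of degree $g+2$. Put $M_i=M(-p_i-p_{i+1})$. Define $E$ by
$$0\to E\to\bigoplus_{i=1}^5M_i\longrightarrow\bigoplus_{i=1}^5M|_{p_i}\to0,\qquad(u_j)_j\mapsto\big(u_{i+1}(p_i)-u_{i+3}(p_i)\big)_i.$$
Then $E$ has rank five and $\chi(E)=0$.

**Proposition 4.1.** *The bundle $E$ is semistable and has no theta divisor.*

*Proof.* Let $L\in J$ satisfy $h^0(ML)=3$. Fix a basis of $H^0(ML)$ and trivialize the fibres at the $p_i$. Write $[a\,b\,c]$ for the determinant of the values of this basis at $a,b,c\in X$. Define
$$u_i(y)=[p_{i+2}\,p_{i+3}\,p_{i+4}]\,[p_i\,p_{i+1}\,y].$$
Then $u_i\in H^0(M_iL)$, and
$$u_{i+1}(p_i)=[p_{i+3}\,p_{i+4}\,p_i]\,[p_i\,p_{i+1}\,p_{i+2}]=u_{i+3}(p_i).$$
So $u=(u_i)$ is a section of $EL$.

For general $L$, each $H^0(M_iL)$ is one-dimensional and all brackets of three distinct $p_j$ are nonzero. Thus $u\neq0$, and $E$ has no theta divisor. Moreover, the five conditions determine a section of $EL$ from any one of its components. So $H^0(EL)=\mathbb Cu$ for general $L$.

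Suppose a proper subbundle $V\subset E$ has $\chi(V)>0$. Then $u\in H^0(VL)$ for general $L$. Fix a general $q\in X$. Since $V_q$ is a proper subspace of $E_q=M_q^{\oplus5}$, there are constants $c_i$, not all zero, such that
$$\sum_ic_iu_i(q)=0\tag{7}$$
for general $L$. By continuity, (7) holds whenever $h^0(ML)=3$.

Take a general canonical divisor $\Gamma$ through $p_3$ and $q$. Since $g\ge3$ and our six points are general, $\Gamma$ is a general canonical divisor and avoids $p_1,p_2,p_4,p_5$. By the general position theorem [ACGH, III.1], it is reduced, and any $g-1$ of its points are independent in the canonical embedding.

Choose an effective divisor $D$ of degree $g-2$ with $D+p_3+q\le\Gamma$. Define $L$ by
$$ML=K(p_1+p_2-D).$$
Then $h^0(ML)=3$. For distinct $a,b,c$, Riemann–Roch gives
$$[a\,b\,c]=0\iff h^0(D+a+b+c-p_1-p_2)>0.$$
We can now evaluate the five terms of (7).

- Every bracket containing both $p_1$ and $p_2$ vanishes. Hence $u_1(q)=u_3(q)=u_4(q)=0$.
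- The divisor $D+p_3+q$ is special of degree $g$, so it moves. Hence $[p_2\,p_3\,q]=0$ and $u_2(q)=0$.
- The only canonical divisor containing $D+p_3$, or $D+q$, is $\Gamma$. So $D+p_3+p_4$ and $D+q+p_5$ are nonspecial and do not move. Neither contains $p_1$ or $p_2$. Hence $u_5(q)=[p_2\,p_3\,p_4][p_5\,p_1\,q]\ne0$.

Thus $c_5=0$. Permuting the indices cyclically gives $c_i=0$ for all $i$, a contradiction. ∎

Lemma 3.4, Propositions 3.7 and 4.1, and Pauly's hyperelliptic example [Pa, Theorem 1.1] together prove **Theorem A**.

## 5. The linear bound

The proof uses the division algebra that obstructs the existence of a universal bundle. The weight argument in Lemma 5.1 goes back to [DN]. Using a division algebra to control generic ranks is suggested by the regularity lemma for spaces of matrices [IQS], [DM].

### Bundles of weight one

Fix $n,\eta,k$ as in Theorem B. We use the usual Quot scheme construction [DN]. Semistable bundles of rank $n$ and determinant $\eta$ are parametrized by a smooth irreducible variety $R$ with an action of a general linear group $G$. The universal bundle $\mathcal F$ on $R\times X$ is equivariant, and scalars act on it with weight one. The stable locus $R^s$ is a principal $G/\mathbb C^*$-bundle over the stable moduli space $\mathcal M$. The tangent space of $\mathcal M$ at $F$ is $H^1(\mathcal End_0F)$, where $\mathcal End_0$ denotes trace-free endomorphisms. Put $\Bbbk=\mathbb C(\mathcal M)$.

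Let $\mathcal C$ be the following $\Bbbk$-linear abelian category. Its objects are equivariant vector bundles of weight one on nonempty invariant open subsets of $R^s$. Its morphisms are equivariant maps defined on some smaller such subset.

An equivariant bundle of weight zero descends to an open subset of $\mathcal M$. It therefore has a frame of invariant rational sections. Applying this to $\mathcal Hom(V,W)$ gives
$$\dim_\Bbbk\operatorname{Hom}_{\mathcal C}(V,W)=\operatorname{rk}V\cdot\operatorname{rk}W.$$
So $\operatorname{Hom}_{\mathcal C}(V,-)$ is exact, and there is a nonzero map between any two nonzero objects. Thus $\mathcal C$ is semisimple with a single simple object $V_0$. Let $D=\operatorname{End}_{\mathcal C}(V_0)$, a division algebra.

**Lemma 5.1.** *We have $\dim_\Bbbk D\ge k^2$.*

*Proof.* Put $w=\operatorname{rk}V_0$, so that $\dim_\Bbbk D=w^2$. Extend $\det V_0$ to an equivariant coherent sheaf on $R$ and take its double dual. Since $R$ is smooth, this gives an equivariant line bundle of weight $w$.

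Choose a stable bundle $F_0$ of rank $n/k$ with $(\det F_0)^k\cong\eta$. A point of $R$ representing $F_0^{\oplus k}$ has stabilizer $GL_k$. This group acts on the fibre of our line bundle by a power of the determinant. Restricting to scalars shows that $k$ divides $w$. ∎

Say that a map $T:\operatorname{End}_{\mathcal C}(V)\to\operatorname{Hom}_{\mathcal C}(W,W')$ has *length at most $\ell$* if
$$T(x)=\sum_{i=1}^\ell a_ixb_i$$
for some morphisms $b_i:W\to V$ and $a_i:V\to W'$.

**Lemma 5.2.** *If $T\ne0$ has length at most $\ell$ and rank $\rho$ over $\Bbbk$, then $\ell\rho\ge k^2$.*

*Proof.* Decompose $V,W,W'$ into copies of $V_0$ and take a nonzero block of $T$. This increases neither length nor rank. We may therefore assume that $T$ maps $D$ to $D$.

For $u\in D$, put $T_u(x)=T(xu)$. Each $\ker T_u$ has codimension at most $\rho$. Their intersection is zero, because $xD=D$ for $x\ne0$. Choose $u_1,\dots,u_m$ successively, each strictly decreasing the common kernel, until that kernel is zero. Then $m\rho\ge\dim_\Bbbk D\ge k^2$.

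For each $j$, some $x$ is killed by $T_{u_1},\dots,T_{u_{j-1}}$ but not by $T_{u_j}$. So the $T_{u_j}$ are independent in the right $D$-vector space of maps $D\to D$. They all lie in the span of the $\ell$ maps $x\mapsto a_ix$. Hence $m\le\ell$. ∎

Here is how such maps arise. Let $W$ be an equivariant family of bundles on $X$, of weight zero, over an invariant open subset of $R^s$. As $F$ varies, $H^0(W\otimes F)$, $H^1(W\otimes F)$ and $F_p$ define objects of $\mathcal C$. For $x\in\operatorname{End}_{\mathcal C}(\mathcal F_p)$, cup product with $\partial_px\in H^1(\mathcal EndF)$ is the composite
$$P_{W,p}(x):\ H^0(W\otimes F)\xrightarrow{\ \mathrm{ev}_p\ }W_p\otimes F_p\xrightarrow{\ 1\otimes x\ }W_p\otimes F_p\xrightarrow{\ \partial_p\ }H^1(W\otimes F).$$
An invariant rational frame of $W_p$ shows that
$$P_{W,p}\text{ has length at most }\operatorname{rk}W.\tag{8}$$

**Lemma 5.3.** *Let $W$ be a fixed bundle of rank less than $k^2$. For general $F\in\mathcal M$, every composite $F^*\to W\to F^*\otimes K$ is zero.*

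*Proof.* Work on the open set where $h^0(W\otimes F)$ is minimal. There all sections deform with $F$, so $P_{W,p}(x)=0$ for trace-free $x$. Hence $P_{W,p}$ has rank at most one. By (8) and Lemma 5.2, it is zero.

So at every $F$ in this open set, $\partial_p((1\otimes x)\phi(p))=0$ for all $x\in\operatorname{End}(F_p)$ and all $\phi:F^*\to W$. By Serre duality, $(\psi\phi)(p)=0$ for every $\psi:W\to F^*\otimes K$. The point $p$ was arbitrary. ∎

### The subbundle generated by the sections

**Proposition 5.4.** *Let $E$ be semistable, with $\chi(E\otimes F)=0$ and $H^0(E\otimes F)\ne0$ for general $F\in\mathcal M$. Let $S_F\subset E$ be the smallest subbundle containing the images of all maps $F^*\to E$. Then $\operatorname{rk}S_F\ge k$ for general $F$.*

*Proof.* Let $s$ be the generic rank of $S_F$, and suppose $s<k$. Choose an invariant dense open set $U\subset R^s$ on which $h^0(E\otimes F)$ is constant and the $S_F$ form a family $S$ of subbundles. Put $Q=E/S$. Both families have weight zero.

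The map $F\mapsto S_F$ to a Quot scheme of $E$ has differential
$$\tau:H^1(\mathcal End_0F)\to\operatorname{Hom}(S,Q).$$
We show that $\tau=0$.

Since $H^0(S\otimes F)=H^0(E\otimes F)$, the coboundary
$$\delta:H^0(Q\otimes F)\to H^1(S\otimes F)$$
is injective. For $\xi\in H^1(\mathcal End_0F)$ and $\phi\in H^0(S\otimes F)$, we have, with compatible sign conventions,
$$\delta\big((\tau(\xi)\otimes1)\phi\big)=\xi\cdot\phi.\tag{9}$$
To check this, represent $\xi$ by a cocycle $(\xi_{ij})$. Extend $\phi$ to a section of the corresponding first-order deformation of $E\otimes F$. Locally the extension is $\phi+\varepsilon\phi_i$, with $\phi_i-\phi_j=\xi_{ij}\phi$. It takes values in the deformed subbundle, so the image of $\phi_i$ in $Q\otimes F$ is $(\tau(\xi)\otimes1)\phi$. This is (9).

Choose a left inverse $\beta$ of $\delta$ in the semisimple category $\mathcal C$. Fix $p,q\in X$ and an invariant rational section $\lambda$ of $Q_q^*$. Define
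$$T(x)=(\lambda\otimes1)\circ\mathrm{ev}_q\circ\beta\circ P_{S,p}(x):\ H^0(S\otimes F)\to F_q.$$
By (8), $T$ has length at most $s$. On the other hand, for trace-free $x$, equation (9) gives
$$T(x)=(\mu_x\otimes1)\circ\mathrm{ev}_q,\qquad\mu_x=\lambda\circ\tau(\partial_px)_q.$$
Here $\mu_x$ is an invariant rational section of $S_q^*$, and these sections form a $\Bbbk$-vector space of dimension $s$. The trace-free elements form a hyperplane, so $T$ has rank at most $s+1$. Since $s(s+1)<k^2$, Lemma 5.2 gives $T=0$.

The invariant rational sections $x$ and $\lambda$ generically span the corresponding fibres. So at every point of $U$,
$$(\tau(\partial_px)\otimes1)\phi=0$$
for all $p$, all trace-free $x\in\operatorname{End}(F_p)$, and all $\phi$. The images of the $\phi$ generically generate $S$, and $Q$ is locally free. Hence $\tau(\partial_px)=0$. By (2.1), $\tau=0$.

Thus $S_F$ is a fixed subbundle $S\subset E$. By Lemma 5.3, every map $S\to F^*\otimes K$ kills the images of all the $\phi$, and is therefore zero. So $H^1(S\otimes F)=0$ and $\chi(S\otimes F)>0$. This means that $\mu(S)>\mu(E)$, a contradiction. ∎

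**Proof of Theorem B.** Suppose $H^0(E\otimes F)\neq0$ for general $F$. Then $H^1(E\otimes F)\ne0$ as well. Apply Proposition 5.4 to $(E,F)$, and also to $(E^*K,F^*)$, where $F^*$ has determinant $\eta^{-1}$. We obtain subbundles
$$S\subset E,\qquad S'\subset E^*K,$$
each of rank at least $k$.

Since $r<2k\le k^2$, Lemma 5.3 applies to $E$. It says that $S$ and $S'$ are orthogonal under the pairing $E\otimes E^*K\to K$. Hence $2k\le r$, a contradiction.

For the consequence, write $d/r=d_0/r_0$ in lowest terms, and take
$$n=kr_0,\qquad e=k\big(r_0(g-1)-d_0\big).$$
Then $\gcd(n,e)=k$. By [DN], the divisors $\Theta_F=\{E:H^0(E\otimes F)\neq0\}$ belong to $|\mathcal L^k|$ on $SU_X(r,d)$. On $U_X(r,d)$, let $\Theta=\Theta_{F_0}$ with $F_0$ of rank $r_0$. Then $\Theta_F\in|k\Theta|$ whenever $\det F=(\det F_0)^k$. We have shown that every point is missed by one of these divisors. The same argument applies when $F_0$ has higher rank. ∎

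## 6. Base points of powers

We transfer to the curve a matrix construction based on the Cayley–Hamilton theorem, of the kind used in [DM].

**Lemma 6.1.** *Put $m=2k(k+1)$. There are $m\times m$ matrices $A_0,A_1,A_2$ such that $\sum_tA_t\otimes X_t$ is singular for all triples of $k\times k$ matrices $X_t$, and invertible for a general triple of size $k+1$.*

*Proof.* Take vector unknowns $v_{ij}$ for $0\le i,j\le k$, and $u_{ij}$ for $0\le i\le k$, $0<j<k$. Set $u_{i0}=0$ and $u_{ik}=v_{ik}$. The equations
$$X_0v_{i+1,j}=X_2v_{ij}\quad(i<k),\qquad X_0u_{ij}=X_0v_{ij}+X_1u_{i,j+1}\quad(j<k)$$
are $m$ equations in $m$ unknowns. They define the $A_t$.

By density it suffices to treat invertible $X_0$, and then to take $(X_0,X_1,X_2)=(1,x,y)$. The system becomes
$$\sum_{j=0}^kx^jy^iv_{0j}=0\qquad(0\le i\le k).$$

In size $k$, a nonzero solution is $v_{0j}=c_jv$, where $v\neq0$ and $\sum c_jt^j$ is the characteristic polynomial of $x$.

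In size $k+1$, choose invertible $x,y$ with $xy=\zeta yx$, where $\zeta$ is a primitive $(k+1)$-st root of unity. The equations become $\sum_j\zeta^{ij}x^jv_{0j}=0$. The Vandermonde matrix $(\zeta^{ij})$ is invertible, so the only solution is zero. ∎

**Proof of Theorem C.** Choose line bundles $M_1,M_2$ of degrees $g$ and $g-2$. Put $B=KM_1M_2^{-1}$, of degree $2g$. The space $\operatorname{Ext}^1(M_1,M_2)=H^0(B)^*$ has dimension $g+1\ge3$. Choose independent elements $e_0,e_1,e_2$ in it, and let
$$0\to M_2^{\oplus m}\to E\to M_1^{\oplus m}\to0$$
be the extension with class $\sum A_t\otimes e_t$. Then $\operatorname{rk}E=4k(k+1)$ and $\chi(E)=0$.

Call a bundle $F$ of rank $n$ and degree zero *good* if $H^1(M_1\otimes F)=H^0(M_2\otimes F)=0$. A general $F$ is good. For good $F$, the classes $e_t$ induce maps
$$X_t(F):H^0(M_1\otimes F)\to H^1(M_2\otimes F)$$
between spaces of dimension $n$, and
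$$H^0(E\otimes F)=\ker\sum_tA_t\otimes X_t(F).\tag{10}$$
By Lemma 6.1 and semicontinuity, $H^0(E\otimes F)\ne0$ for every semistable $F$ of rank $k$ and degree zero.

To prove that $E$ is semistable, we show that for every $n$ the triples $(X_t(F))$, written in all bases, are Zariski dense.

Choose general effective divisors $D_1,\dots,D_n$ of degree $g$, and sections $b_i\in H^0(B)$ with divisors $D_i+D_i'$. These divisors are reduced and pairwise disjoint, and $h^0(D_i)=h^0(D_i')=1$. The diagonal matrix $(b_i)$ factors as
$$\mathcal O^{\oplus n}\subset V=\bigoplus_i\mathcal O(D_i)\subset B^{\oplus n}.$$

Let $T$ be an $n\times n$ matrix with entries in $H^0(B)$, close to this diagonal matrix in the classical topology. Its determinant has simple zeros. Let $V_T\subset B^{\oplus n}$ be the preimage of the part of $\operatorname{coker}T$ supported near $\sum D_i$. The $V_T$ form a deformation of $V$. By semicontinuity and Riemann–Roch,
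$$h^0(V_T)=h^0(V_T^*B)=n.$$
So $F=V_TM_1^{-1}$ is good. In the bases given by $\mathcal O^{\oplus n}\to V_T\to B^{\oplus n}$, the pairing $H^0(V_T)\otimes H^0(V_T^*B)\to H^0(B)$ has matrix $T$. By Serre duality, $X_t(F)=e_t(T)$. As $T$ varies, these triples fill a nonempty open set in the classical topology. This proves density.

Take $n=k+1$. By Lemma 6.1 and (10), some $F$ of degree zero has $H^0(E\otimes F)=0$. Then no subsheaf of $E$ can have positive Euler characteristic, so $E$ is semistable.

Finally, we use strange duality [Be], [MO]: on every curve, the divisors $\Theta_F$ with $F\in U_X(k,k(g-1))$ span $|\mathcal L^k|$ on $SU_X(r)$. It follows that a twist of $E$ with trivial determinant is a base point of $|\mathcal L^k|$. For larger $r$, add line bundles of degree $g-1$ to $E$ before twisting. ∎
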